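\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\CBI}{\mathrm{CBI}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\inv}{\mathord{-}}
\newcommand{\mtrue}{\top^{*}}
\newcommand{\mfalse}{\bot^{*}}
\newcommand{\wand}{\mathrel{-\mkern-6mu*}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\pg}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Classical BI and relation algebras]{Classical BI and Relation
Algebras: Finite Representability and Flexible Atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask when a finite relational model of Classical BI ($\CBI$) is the
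image of a model in which resources combine deterministically. For models
in which every resource is its own dual, this is a representation problem
for finite relation algebras. We prove that no algorithm separates the
finite models that are images of a group $\Z_2^n$ from those whose
relation algebra has no representation at all. In particular, it is
undecidable whether a finite relation algebra has a representation on a
finite set, a question left open by Hirsch and Hodkinson. The same method
proves the flexible atom conjecture: every finite integral relation
algebra with a flexible atom has a finite representation. If the algebra
is commutative, the representation can be taken over an Abelian group.
\end{abstract}

\maketitle

\section{Introduction}

Formulas of bunched logic describe resources and the ways in which they
can be combined. The standard proof systems are complete for
\emph{relational} models, where a combination may have several outcomes,
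whereas in most applications it has at most one. Brotherston and
Calcagno~\cite{BC10}, who introduced Classical BI ($\CBI$), exhibit a
three-element model refuting a formula that holds in all partial
functional models, so the gap is real. They also show that the partial
functional models whose two distinguished elements $e$ and $\infty$
coincide are just the Abelian groups, and they ask how far the passage
from a commutative monoid to its group extends to relational structures.

Non-determinism can, however, be a mere effect of abstraction. If we sort
the elements of a group into finitely many classes, then the sum of two
classes will usually meet several others. When each such sum is a union of
classes we obtain a finite relational model, which we say is
\emph{realised} in the group. Any formula refuted in this model is also
refuted in the group. In this paper we ask which finite models arise in
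this way. The question belongs equally to the theory of relation algebras,
and our answers settle two problems of that theory which, to our
knowledge, were open.

\pg{Logical perspective:}
We show that realisability is undecidable, whether we allow all partial
functional models, only the finite ones, or only the groups $\Z_2^n$ of bit
vectors. Thus even when a finite countermodel to a $\CBI$-formula is given,
one cannot decide whether the formula also has a deterministic
countermodel. On the other hand, we give a simple sufficient condition for
realisability in a finite group.

\pg{Algebraic perspective:}
Hirsch and Hodkinson~\cite{HH01} proved that representability of finite
relation algebras is undecidable. They left open whether representability
\emph{on a finite set} is decidable (see~\cite{HH02,HJ12}).
Theorem~\ref{thm:main} shows that it is not, even for symmetric integral
algebras. It also gives the undecidability of ordinary representability
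and of group representability for these algebras.

A non-identity atom is \emph{flexible} if it lies below the product of any
two non-identity atoms. A finite integral algebra with such an atom has an
infinite representation~\cite{Comer84}, and the \emph{flexible atom
conjecture} asserts that it has a finite one
(see~\cite{Maddux94,JMT95,AMM08}). Theorem~\ref{thm:flex} proves the
conjecture.

\pg{Method:}
Both proofs colour a finite vector space on two scales. A few \emph{sparse}
elements lie in one subspace. Many \emph{dense} elements lie in cosets of
that subspace, and their colours are read off through linear maps, one for
each coset. The constraints to be respected can then be checked one map at
a time, while the independence of the maps supplies the decompositions
that a representation demands.

Section~\ref{sec:models} gives the definitions and states our results.
Section~\ref{sec:flex} treats flexible atoms, which show the method in its
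simplest form, and Section~\ref{sec:undec} proves undecidability. Related
work is discussed in Section~\ref{sec:related}.

\section{Realisations and representations of $\CBI$-models}
\label{sec:models}

In this section we recall the models of $\CBI$, relate them to relation
algebras, and state our two theorems. An operation
$\circ:M\times M\to\mathcal P(M)$ is always extended pointwise to subsets
of $M$.

\begin{defn}[$\CBI$-model~\cite{BC10}]
A \emph{$\CBI$-model} is a tuple $\langle M,\circ,e,\inv,\infty\rangle$ in
which $\circ$ is associative and commutative, $x\circ e=\{x\}$, and
$\inv x$ is the unique $y$ with $\infty\in x\circ y$. It is \emph{partial
functional} if no $x\circ y$ has more than one element.
\end{defn}

Propositional variables denote subsets of $M$, and the additive
connectives are Boolean. The formula $\mtrue$ holds only at $e$, and
$\mfalse$ fails only at $\infty$. The formula $F*G$ holds at $z$ if
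$z\in x\circ y$ for some $x$ satisfying $F$ and $y$ satisfying $G$. The
formula $F\wand G$ holds at $x$ if $G$ holds throughout $x\circ y$ whenever
$y$ satisfies $F$. We regard an Abelian group as a $\CBI$-model with
$\infty=e=0$. Every partial functional model with $\infty=e$ is of this
form~\cite[Prop.~5.1]{BC10}.

\begin{defn}[Realisation]
A \emph{realisation} of a $\CBI$-model $M$ in a $\CBI$-model $N$ is a map
$f:N\to M$ such that $f^{-1}(e)=\{e\}$, $f^{-1}(\infty)=\{\infty\}$, and
$f^{-1}(x)\circ f^{-1}(y)=f^{-1}(x\circ y)$ for all $x,y\in M$.
\end{defn}

\begin{proposition}[Characteristic formulas]\label{prop:char}
From a finite $\CBI$-model $M$ one can compute a formula $\chi_M$ that is
refuted in a $\CBI$-model $N$ iff $M$ has a realisation in $N$. In
particular, $M$ refutes $\chi_M$.
\end{proposition}

\begin{proof}
Take a variable $P_x$ for each $x\in M$. Let $\Theta$ be the conjunction of
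$\bigvee_xP_x$, $P_e\leftrightarrow\mtrue$,
$P_\infty\leftrightarrow\neg\mfalse$, all $\neg(P_x\wedge P_y)$ with
$x\ne y$, and all $P_x*P_y\leftrightarrow\bigvee_{z\in x\circ y}P_z$. Put
$\chi_M=\neg(\mtrue\wedge(\top\wand\Theta))$. An environment refutes
$\chi_M$ iff it makes $\Theta$ hold everywhere, that is, iff the
denotations of the $P_x$ are the fibres of a realisation.
\end{proof}

We describe a finite integral relation algebra by its atoms.

\begin{defn}[Polygroup / representation]
A \emph{polygroup} is a tuple $\langle M,\circ,e,\inv\rangle$ in which
$\circ$ is associative, $x\circ e=e\circ x=\{x\}$, $\inv\inv x=x$, and
\[
z\in x\circ y\iff x\in z\circ\inv y\iff y\in\inv x\circ z .
\]
It is \emph{symmetric} if $\inv x=x$ for all $x$. An element $f_0\neq e$ is
\emph{flexible} if $f_0\in x\circ y$ for all $x,y\ne e$. A
\emph{representation} of $M$ on a nonempty set $\Omega$ is a map
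$\mu:\Omega^2\to M$ such that
\begin{enumerate}
\item $\mu(u,v)=e$ iff $u=v$, and $\mu(v,u)=\inv\mu(u,v)$;
\item $\mu(u,v)\in x\circ y$ iff $\mu(u,w)=x$ and $\mu(w,v)=y$ for some
$w\in\Omega$.
\end{enumerate}
\end{defn}

The finite integral relation algebras are exactly the powerset algebras of
finite polygroups. Such an algebra is representable, or representable on a
finite set, iff its polygroup is (see~\cite{Comer84,HH02}).
By~\cite[Prop.~2.3]{BC10}, the commutative polygroups are the $\CBI$-models
satisfying $\infty=e$ and $\inv(x\circ y)=\inv x\circ\inv y$. In
particular, symmetric polygroups are the same as $\CBI$-models in which
$\inv$ is the identity, and we call these \emph{symmetric $\CBI$-models}. A
realisation $f$ of a commutative polygroup in an Abelian group $G$ gives a
representation on $G$, namely $\mu(u,v)=f(v-u)$.

We can now state our main results.

\begin{theorem}[Inseparability]\label{thm:main}
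No decidable set of finite symmetric $\CBI$-models contains every model
that is realised in some $\Z_2^n$ and contains only models that have a
representation.
\end{theorem}

\begin{theorem}[Flexible atom conjecture]\label{thm:flex}
Every finite polygroup with a flexible element has a representation on a
finite set. If it is commutative then it is realised in a finite Abelian
group, and if it is symmetric then it is realised in some $\Z_2^n$.
\end{theorem}

\begin{corollary}[Undecidability]\label{cor:undec}
\leavevmode
\begin{enumerate}
\item It is undecidable whether a finite symmetric integral relation
algebra is representable, and whether it is representable on a finite set.
No computable function of the algebra bounds the size of its least finite
representation, when one exists.
\item It is undecidable whether a finite $\CBI$-model is realised in a
partial functional model, whether it is realised in a finite one, and
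whether it is realised in some $\Z_2^n$.
\item Given a formula together with a finite $\CBI$-model refuting it, it
is undecidable whether the formula is true in all partial functional
models, and whether it is true in all finite ones.
\end{enumerate}
\end{corollary}

\begin{proof}
If a symmetric model is realised in a partial functional model $N$, then
$\infty=e$ in $N$, so $N$ is an Abelian group. Hence, for symmetric models,
each property in (1) and (2) follows from realisability in some $\Z_2^n$
and implies representability, and Theorem~\ref{thm:main} applies. A
computable bound would allow finite representability to be decided by
exhaustive search. Part (3) follows from (2) by
Proposition~\ref{prop:char}.
\end{proof}

\section{Models with a flexible element}
\label{sec:flex}

In this section we prove Theorem~\ref{thm:flex}. We begin with a lemma that
will also be used in Section~\ref{sec:undec}.

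\begin{lemma}[Independent linear maps]\label{lem:generic}
Let $X$ and $R$ be finite vector spaces over a finite field $\F$, and let
$\cL$ be a nonempty set of linear maps $X\to R$. Put $Y=\F^n$ and
$U=X\oplus Y$. For all large $n$ there are linear maps $L_j:U\to R$ with
$L_j|_X\in\cL$, and vectors $v_j\in R$, for $1\le j\le3n^2$, such that:
\begin{enumerate}[\rm(a)]
\item if $j\ne j'$ then $(L_j,L_{j'})$ maps $Y$ onto $R\times R$;
\item for all $\sigma\in\cL$, $y\in Y\setminus\{0\}$, $u\in U$ and
$r,r'\in R$ there is $j\le n^2$ with $L_j|_X=\sigma$, $L_jy=r$ and
$L_ju+v_j=r'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all the $L_j|_X$, $L_j|_Y$ and $v_j$ uniformly and independently. An
instance of (a) fails only if a nonzero functional on $R\times R$ vanishes
on the image of $Y$. This has probability at most $|R|^2|\F|^{-n}$. An
instance of (b) fails with probability $(1-|\cL|^{-1}|R|^{-2})^{n^2}$.
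There are $O(n^4)$ instances of (a) and $O(|\F|^{2n})$ instances of (b), so
the probability that any of them fails tends to $0$.
\end{proof}

Fix a finite polygroup $M$ with a flexible element $f_0$, and call its
elements other than $e$ \emph{colours}. Let $\F=\F_2$ if $M$ is symmetric
and $\F=\F_5$ otherwise. Let $P$ be a set containing eight points of each
colour, and let $R$ be the $\F$-space with basis $P$. For each colour $a$
put
\[
S_a=R\setminus\bigl(\{0\}\cup
\{p-p' \mid p,p'\in P,\ \col p\notin a\circ\col p'\}\bigr).
\]
Since $|P|\ge8$, we have $|S_a|>|R|/2$. A nonzero difference $p-p'$
determines the ordered pair $(p,p')$ if $\F=\F_5$, and the unordered pair
if $\F=\F_2$. In either case it follows that, for $p\ne p'$,
\begin{equation}\label{eq:Sa}
p-p'\in S_a\iff\col p\in a\circ\col p'.
\end{equation}

Let $X$ be an $\F$-space with a basis containing $|R|+2$ vectors of each
colour. If a basis vector $\xi$ has colour $a$, give $-\xi$ the colour
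$\inv a$. No other vector of $X$ is coloured, so no three coloured vectors
sum to $0$. Let $\cL$ be the set of linear maps $X\to R$ that, for each
$a$, map the basis vectors of colour $a$ \emph{onto} $S_a$.

\begin{lemma}[Supply of differences]\label{lem:diff}
\leavevmode
\begin{enumerate}
\item Let $r\in R$ and let $a,b$ be colours. Unless $r\in P$ and
$\col r\notin a\circ b$, there is $p'\in P$ of colour $b$ with
$r-p'\in S_a$.
\item Let $d\in X\setminus\{0\}$ and let $p\ne p'$ be in $P$. Unless $d$ is
coloured and $\col p\notin\col d\circ\col p'$, there is $\sigma\in\cL$ with
$\sigma d=p-p'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $r\in P$, take any $p'\ne r$ of colour $b$ and use \eqref{eq:Sa}. If
$r\notin P$ and $r-p'\notin S_a$, then $r=p'+p_1-p_2$ for some
$p_1,p_2\in P$, and $p'$ does not cancel. So $r$ has at most three nonzero
coordinates, including the one at $p'$. This excludes at most three points
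$p'$.

(2) There are enough basis vectors to meet the surjectivity requirements
without using any two given ones. If $d=\pm\xi$ for a basis vector $\xi$,
put $\sigma\xi=\pm(p-p')$; this is permitted by \eqref{eq:Sa}. If $\F=\F_5$
and $d=\pm2\xi$, the required value of $\sigma\xi$ has coefficients $\pm2$,
so it lies in every $S_a$. Otherwise $d$ involves two basis vectors
$\xi,\xi'$. Define $\sigma$ on all the other basis vectors first. The
equation $\sigma d=p-p'$ then determines a bijection between the values of
$\sigma\xi$ and those of $\sigma\xi'$. More than half of the values are
permitted for each, so some solution is permitted for both.
\end{proof}

\pg{Proof of Theorem~\ref{thm:flex}.}
Apply Lemma~\ref{lem:generic} with $n$ a power of $|\F|$. Together with
Lemma~\ref{lem:diff}(2), it gives the following.
\begin{itemize}
\item[$(*)$] Let $u\ne u'$ be in $U$ and $p\ne p'$ in $P$. Unless $u-u'$ is
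coloured and $\col p\notin\col(u-u')\circ\col p'$, there is $j\le n^2$ with
$L_ju+v_j=p$ and $L_ju'+v_j=p'$.
\end{itemize}

Let $\Omega$ be the disjoint union of $U$ and $\{1,\dots,n^2\}$. Give the
pair $(u,u')$ the colour of $u-u'$, if that vector is coloured. If
$L_ju+v_j=p\in P$, give $(u,j)$ the colour $\col p$ and $(j,u)$ the colour
$\inv\col p$. Call all other pairs of distinct points \emph{blank}.

A triangle with three coloured sides has vertices $u$, $u-\xi$ and $j$,
where $\xi$ is a basis vector of some colour $a$. Since $L_j\xi\in S_a$,
the colour of $(u,j)$ lies in $a\circ b$, where $b$ is the colour of
$(u-\xi,j)$. So every such triangle is consistent with $\circ$.

Next let $a,b$ be colours, and take a pair that either is blank or has a
colour in $a\circ b$. We claim that its points are joined by a path with
colours $a,b$.
\begin{itemize}
\item For $(u,j)$, apply Lemma~\ref{lem:diff}(1) to $r=L_ju+v_j$. Choose a
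basis vector $\xi$ of colour $a$ with $L_j\xi=r-p'$, and pass through
$u-\xi$. Pairs $(j,u)$ follow by reversal.
\item For $(u,u')$, apply $(*)$ with $\col p=a$ and $\col p'=\inv b$, and
pass through $j$.
\item For $(j,j')$, use Lemma~\ref{lem:generic}(a) to find a suitable
$u\in U$.
\end{itemize}
Every point also starts a pair of each colour. Finally, give each blank
pair the value $f_0$ in one direction and $\inv f_0$ in the other, and give
the diagonal the value $e$. As $f_0$ is flexible, no inconsistent triangle
is created, and we have a representation on $\Omega$.

Now suppose that $M$ is commutative. Index the first $n^2$ maps by an
$\F$-space $W$ of that size, and put $G=U\times W\times\F$. Give $(d,0,0)$
the colour of $d$, if any. If $L_wu=p\in P$, give $(u,w,1)$ the colour
$\col p$ and its negative the colour $\inv\col p$.

No sum $\pm1\pm1\pm1$ vanishes in $\F$. So, up to sign and order, the only
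relations among three coloured elements are
$(u,w,1)=(\xi,0,0)+(u-\xi,w,1)$, and these are consistent as before. Let
$z\ne0$ either be uncoloured or have a colour in $a\circ b$. Then $z$ is a
sum of elements of colours $a$ and $b$. For $z=(u,w,\pm1)$ this follows
from Lemma~\ref{lem:diff}(1), and for $z=(u,0,0)$ from $(*)$. In the
remaining cases we use two elements with last coordinates $\pm1$ taken from
different maps $L_w$, and apply Lemma~\ref{lem:generic}(a). We obtain a
realisation by sending $0$ to $e$, and each remaining uncoloured $z$ and
$-z$ to $f_0$ and $\inv f_0$. \qed

\section{Undecidability of realisation}
\label{sec:undec}

In this section we prove Theorem~\ref{thm:main}. We reduce from the
following result, which Bridson and Wilton extract from the work of
Slobodskoi~\cite{Slob81} and Kharlampovich~\cite{Khar81}.

\begin{theorem}[{\cite[\S2]{BW15}}]\label{thm:BW}
There is a finitely presented group $\Gamma$ for which no decidable set of
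words contains every word that is nontrivial in some finite quotient of
$\Gamma$, and no word that is trivial in $\Gamma$.
\end{theorem}

The argument has three parts. In subsection~\ref{ss:tables} we turn a
fragment of a group multiplication table into a finite structure, and show
that any representation of the structure embeds the table in a group. In
subsection~\ref{ss:seeds} we show that a table taken from a finite group
yields a partial realisation, which we call a seed. In
subsection~\ref{ss:complete}, the main step, we turn any seed into a
realisation in some $\Z_2^n$.

\subsection{Group tables as $\CBI$-models}
\label{ss:tables}

\begin{defn}[Scheme]\label{def:scheme}
A \emph{scheme} consists of a finite set $C$ of \emph{colours}, a set of
three-element subsets of $C$ called \emph{lines}, and a set of four-element
subsets of $C$ called \emph{critical}. A \emph{pair} is a multiset of two
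colours. A \emph{free type} is a set of pairs, no two of which have a
critical union.

The \emph{structure of the scheme} has as its elements a unit $e$, the
colours and the free types. We put $\inv x=x$, $\infty=e$ and
$x\circ e=e\circ x=\{x\}$. For $x,y\ne e$ we put $e\in x\circ y$ iff $x=y$.
For $x,y,z\ne e$ we put $z\in x\circ y$ iff one of the following holds:
\begin{enumerate}
\item $x,y,z$ are colours forming a line;
\item two of them are colours, and they form a pair belonging to the third,
which is a free type;
\item at least two of them are free types.
\end{enumerate}
\end{defn}

This structure is a symmetric $\CBI$-model iff $\circ$ is associative,
which is a decidable condition. Associativity is automatic if there is a
map from an Abelian group onto the structure satisfying the conditions for
a realisation.

\begin{defn}[Table]
A \emph{table} is a finite set $S$ with an element $1$ and a set
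$T\subseteq S^3$, such that any two coordinates of a triple in $T$
determine the third, and for each $a\in S$ there is $a'\in S$ with
\[
(1,a,a),\ (a,1,a),\ (a,a',1),\ (a',a,1)\in T .
\]
An \emph{embedding} of the table is an injection $\sigma$ of $S$ into a
group with $\sigma_a\sigma_b=\sigma_c$ for all $(a,b,c)\in T$. The table is
\emph{finitely induced} if $S$ is a subset of a finite group and $T$
consists of all triples $(a,b,ab)$ that lie in $S^3$.
\end{defn}

The scheme of a table has colours $g_1,g_2,g_3$, colours $r_a,s_a,t_a$ for
each $a\in S$, and a colour $q_\tau$ for each $\tau\in T$. Each
$\tau=(a,b,c)\in T$ contributes the seven lines of a Fano plane,
\begin{gather*}
\{g_1,g_2,r_a\},\quad\{g_2,g_3,s_b\},\quad\{g_1,g_3,t_c\},\quad
\{r_a,s_b,t_c\},\\
\{q_\tau,g_1,s_b\},\quad\{q_\tau,g_2,t_c\},\quad\{q_\tau,g_3,r_a\},
\end{gather*}
and three critical sets,
\[
\{g_1,g_3,r_a,s_b\},\qquad\{g_2,g_3,r_a,t_c\},\qquad\{g_1,g_2,s_b,t_c\}.
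\]
We write $M_T$ for the structure of this scheme.

\begin{proposition}[From representations to groups]\label{prop:force}
If $M_T$ is a $\CBI$-model with a representation, then the table has an
embedding.
\end{proposition}

\begin{proof}
Let $\mu$ be a representation on $\Omega$. Fix $o\in\Omega$ and put
$\Omega_i=\{u\mid\mu(o,u)=g_i\}$. These three sets are nonempty and
disjoint. Let
\[
R_a\subseteq\Omega_1\times\Omega_2,\qquad
S_a\subseteq\Omega_2\times\Omega_3,\qquad
T_a\subseteq\Omega_1\times\Omega_3
\]
consist of the pairs on which $\mu$ takes the values $r_a$, $s_a$ and $t_a$
respectively. The first three kinds of line ensure that each of these
relations has full domain and range.

Let $(a,b,c)\in T$, and suppose $u\,R_a\,v\,S_b\,w$. Then $u\ne w$, and
$\mu(u,w)$ lies in both $g_1\circ g_3$ and $r_a\circ s_b$. The union of
these two pairs is critical, so $\mu(u,w)$ is not a free type. It is
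therefore a colour on a line with $r_a$ and $s_b$, and hence equals $t_c$.
Thus $R_aS_b\subseteq T_c$. The other two critical sets give
$R_a^{-1}T_c\subseteq S_b$ and $T_cS_b^{-1}\subseteq R_a$ in the same way.

All three inclusions are equalities. For example, if $u\,T_c\,w$, choose
$v$ with $u\,R_a\,v$; then $v\,S_b\,w$ by the second inclusion. Using the
equalities for the triples $(b,1,b)$, $(1,b,b)$, $(a,b,c)$ and $(c,1,c)$ in
turn, we obtain
\[
R_aR_1^{-1}R_b=R_aR_1^{-1}T_bS_1^{-1}=R_aS_bS_1^{-1}=T_cS_1^{-1}=R_c .
\]
So the relations $\sigma_a=R_aR_1^{-1}$ satisfy $\sigma_a\sigma_b=\sigma_c$
for $(a,b,c)\in T$. By the definition of a table, they generate a group
with identity $\sigma_1$. They are distinct because $\sigma_aR_1=R_a$, and
the $R_a$ are nonempty and disjoint.
\end{proof}

\subsection{From finite groups to seeds}
\label{ss:seeds}

Fix a scheme, and suppose that some nonzero elements of an $\F_2$-space
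have been given colours. The other nonzero elements are \emph{blank}. The
\emph{type} of an element $z$ is the set of pairs $\{\col x,\col y\}$ for
which $z=x+y$. A \emph{critical quadruple} consists of four coloured
elements whose sum is $0$ and whose colours form a critical set. Note that
its members have distinct colours.

\begin{defn}[Seed]
A \emph{seed} is a finite $\F_2$-space $B$ with a partial colouring such
that:
\begin{itemize}
\item[(C1)] the type of any element of colour $c$ is the set of pairs
forming a line with $c$;
\item[(C2)] the sum of any two members of a critical quadruple is coloured;
\item[(C3)] for each colour $c$ there is a linear functional $\varphi_c$ on
$B$ that has value $1$ on some element of colour $c$, but not on all four
members of any critical quadruple.
\end{itemize}
\end{defn}

\begin{proposition}\label{prop:seed}
The scheme of a finitely induced table has a seed.
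\end{proposition}

\begin{proof}
Let $H$ be the finite group. Let $B$ have a basis of \emph{vertices},
namely $o$ together with three layers $\{h^i\mid h\in H\}$ for $i=1,2,3$.
For $h\in H$, $a\in S$ and $\tau=(a,b,c)\in T$, assign colours as follows:
\begin{gather*}
o+h^i\mapsto g_i,\qquad h^1+(ha)^2\mapsto r_a,\qquad
h^2+(ha)^3\mapsto s_a,\\
h^1+(ha)^3\mapsto t_a,\qquad o+h^1+(ha)^2+(hc)^3\mapsto q_\tau .
\end{gather*}
The coloured elements of weight two are the edges of a graph, and those of
weight four are its $4$-cliques. Each $4$-clique forms, with its six edges,
a Fano plane whose lines are coloured as in the scheme. Every triangle of
the graph lies in a $4$-clique.

Consider three coloured elements with sum $0$. A sum of two cliques omits
$o$ and meets each layer in an even number of vertices, so it is not
coloured. Hence our three elements are either a triangle, or a clique with
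one of its perfect matchings, and in both cases their colours form a line.
Every line occurs in this way. Left multiplication by $H$ preserves colours
and is transitive on the elements of each colour, so (C1) follows.

A critical quadruple is a $4$-cycle through $o$ with one vertex in each
layer. Its two edges that avoid $o$ match two coordinates of a triple in
$T$, so the cycle spans a $4$-clique. This gives (C2). For (C3), take the
coordinate at any vertex of an element of colour $c$; at most two edges of
a $4$-cycle contain that vertex.
\end{proof}

\subsection{From seeds to realisations}
\label{ss:complete}

\begin{proposition}[Completion of seeds]\label{prop:complete}
If a scheme has a seed, then its structure is a $\CBI$-model that is
realised in some $\Z_2^n$.
\end{proposition}

Fix a seed $B$. We will colour a finite $\F_2$-space $G$ so that (C1) and
(C2) hold, together with two further conditions:
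\begin{itemize}
\item[(C4)] Let $z\ne0$, let $a$ be a colour and let $\Sigma$ be a free
type. If $z$ is coloured, assume that $\{\col z,a\}\in\Sigma$. Then $z$ is
the sum of an element of colour $a$ and a blank element of type $\Sigma$.
\item[(C5)] Every $z\ne0$ is the sum of two blank elements of any two given
free types.
\end{itemize}
These conditions suffice. By (C2), the type of every blank element is free.
Send $0$ to $e$, each coloured element to its colour, and each blank
element to its type. This map is onto by (C4) and (C5). It respects clause
(1) of Definition~\ref{def:scheme} by (C1), clause (2) by the definition of
type and (C4), and clause (3) by (C4) and (C5). So it is a realisation.

As in Section~\ref{sec:flex}, each dense element of $G$ will be coloured
through a linear map. That map now has two parts. The first, $\pi$, is
common to all cosets and excludes unwanted critical quadruples. The second,
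$\rho$, varies with the coset and is used to produce prescribed types.

\pg{Names.}
For each $i\in\{1,2,3\}$ and each colour $c$, take $|C|^2+4$ copies of $B$,
each equipped with $\varphi_c$. Call all these copies \emph{components},
and list them as $(B_j,\varphi_j)$ for $j\in J$. An element of $B_j$ is
\emph{odd} or \emph{even} according to the value of $\varphi_j$. A
\emph{name} is an odd coloured element of a component. Let $V^i$ be the set
of names in the components taken for $i$, and let $V=V^1\cup V^2\cup V^3$.

Let $K$ be the direct sum of the components and a further space, large
enough that $|K|>2|B||V|^3$. For $I\subseteq\{1,2,3\}$ write $V^I$ for the
sumset $\sum_{l\in I}V^l$, and put
\[
D=V^{\{1,2,3\}},\qquad E^i=V^{\{1,2,3\}\setminus\{i\}} .
\]

\begin{lemma}[Sums of names]\label{lem:names}
\leavevmode
\begin{enumerate}
\item No three names sum to $0$, and no four names form a critical
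quadruple.
\item Let $k\in K$, $i\in\{1,2,3\}$ and $I\subseteq\{1,2,3\}$. Unless
$i\in I$ and $k\in V^{I\setminus\{i\}}$, the names $p\in V^i$ with
$k+p\in V^I$ lie in at most four components.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If some names sum to $0$, then each component contains an even number
of them. Two distinct names cannot cancel, so a critical quadruple of names
would lie in one component, contrary to (C3).

(2) If $k+p\in V^I$, then $k$ is a sum of at most four names, one of which
is $p$. By hypothesis $p$ is not repeated, so $k$ has a nonzero part in the
component of $p$. But $k$ has nonzero parts in at most four components.
\end{proof}

\begin{defn}[Pattern]
A \emph{pattern} is a triple $\kappa=(i,k,\Pi)$, where $i\in\{1,2,3\}$,
$k\in K\setminus E^i$, and $\Pi\subseteq C\times V^i$ is a set of
\emph{slots}. We require that the names of different slots lie in different
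components, that $k+p\notin D$ for each $(a,p)\in\Pi$, and that
$\{\{a,\col p\}\mid(a,p)\in\Pi\}$ is a free type. This is the \emph{type}
of $\kappa$.
\end{defn}

\begin{lemma}[Existence of patterns]\label{lem:patterns}
For every $k\notin E^i$ and every free type $\Sigma$ there is a pattern
$(i,k,\Pi)$ of type $\Sigma$. If $p\in V^i$, $k+p\notin D$ and
$\{a,\col p\}\in\Sigma$, then $k\notin E^i$ and we may require
$(a,p)\in\Pi$.
\end{lemma}

\begin{proof}
If $k\in E^i$ then $k+V^i\subseteq D$, which explains the middle assertion.
Now choose one slot for each pair in $\Sigma$, starting with $(a,p)$ if it
is given. There are at most $|C|^2$ pairs. By Lemma~\ref{lem:names}(2), the
condition $k+p'\notin D$ on a new name $p'$ excludes at most four
components. So an unused component with a name of the required colour is
always available.
\end{proof}

\pg{Levels and blocks.}
Let $F$ be a large finite field of characteristic $2$, and put $R=F^2$.
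Give each pattern $\kappa$ two one-dimensional $F$-subspaces of $R$, with
all these subspaces distinct. Let $Z_\kappa$ be the set of nonzero points
of the two subspaces, and put $Z=\bigcup_\kappa Z_\kappa$. Then
\begin{equation}\label{eq:cover}
R\setminus\{0\}\subseteq Z_\kappa+Z_{\kappa'}
\quad\text{for all patterns }\kappa,\kappa'.
\end{equation}
Indeed, a point outside two distinct subspaces is a sum of nonzero points
of them, and a nonzero point of a subspace is a sum of two other nonzero
points of it.

Call a linear map $\alpha:B\to K$ \emph{admissible} if it sends no coloured
element into $D$. The canonical map onto any component is admissible.
Moreover, for each coloured $b\in B$ and each $k\notin D$, some admissible
$\alpha$ has $\alpha b=k$. To see this, choose $\alpha$ uniformly subject
to $\alpha b=k$. Every other coloured element then has a uniformly
distributed image, and $|B||D|<|K|$.

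Let $N=|J|+2+\sum_{\kappa=(i,k,\Pi)}|\Pi||Z_\kappa|$. Let $X$ be the direct
sum of $N$ copies of $B$ for each admissible $\alpha$. We call these copies
\emph{blocks}, and colour each of them like $B$; no other element of $X$ is
coloured. Let $\pi:X\to K$ be the linear map that is $\alpha$ on the blocks
taken for $\alpha$. It sends no coloured element into $D$. It is onto,
since its image contains $K\setminus D$, which is more than half of $K$.
The number of patterns does not depend on $F$, so both $|Z|$ and the number
of coloured elements of $X$ are $O(|F|)$.

\begin{defn}[Layout]
For a linear map $\rho:X\to R$, call $\rho x$ the \emph{level} of $x$. The
map is a \emph{layout} if the following hold.
\begin{itemize}
\item[(L1)] For each $j\in J$ there is a block $X_j$ that $\pi$ maps
canonically onto $B_j$, and a level $\lambda_j\notin Z\cup\{0\}$. The
coloured elements of level $\lambda_j$ are exactly the odd coloured
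elements of $X_j$. The coloured elements of level $0$ are exactly the even
coloured elements of the blocks $X_j$.
\item[(L2)] For each pattern $\kappa=(i,k,\Pi)$ and each
$\lambda\in Z_\kappa$, the coloured elements of level $\lambda$ correspond
bijectively to the slots of $\kappa$. The element $h$ corresponding to
$(a,p)$ has $\col h=a$ and $\pi h=k+p$.
\item[(L3)] Any other level has at most one coloured element.
\end{itemize}
\end{defn}

\begin{lemma}[Existence of layouts]\label{lem:layout}
Let $F$ be sufficiently large. Let $\kappa=(i,k,\Pi)$ be a pattern and let
$z\in X\setminus\{0\}$. If $z$ is coloured, assume that $\Pi$ has a slot
$(\col z,p)$ with $\pi z=k+p$. Then some layout $\rho$ has
$\rho z\in Z_\kappa$.
\end{lemma}

\begin{proof}
We define $\rho$ on one or two blocks at a time. Call a level \emph{fresh}
if it is outside $Z\cup\{0\}$ and no coloured element has yet received it.
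At every stage, all but $O(|F|)$ of the $|F|^2$ levels are fresh.

Let $X'$ be a sum of at most two blocks, let $u\in X'\setminus\{0\}$, and
let $\lambda\ne0$. We can define $\rho$ on $X'$ so that $\rho u=\lambda$
and the coloured elements other than $u$ receive distinct fresh levels. For
suppose that $\rho$ is chosen uniformly subject to $\rho u=\lambda$. Each
of these boundedly many elements has a uniformly distributed level. The sum
of two of them has either a uniformly distributed level or the level
$\lambda\neq0$. So the probability of failure is $O(1/|F|)$. In the same
way, we can give distinct fresh levels to all the coloured elements of a
block.

Suppose first that $z$ is not coloured. Set aside two blocks in which $z$
has a nonzero part, or one if there is only one, and let $u$ be the part of
$z$ in these blocks. Note that $u$ is not coloured. Among the other blocks
choose the $X_j$, and on $X_j$ put $\rho x=\varphi_j(\pi x)\lambda_j$ with
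$\lambda_j$ fresh. For each level in $Z$ and each slot of its pattern,
choose a new block containing an element with the colour and $\pi$-value
required by (L2). Give that element this level, and give the other coloured
elements of the block fresh levels. The choice of $N$ provides enough
blocks. In all remaining blocks that were not set aside, use fresh levels.
Now $\rho(z+u)$ is defined. Choose $\lambda\in Z_\kappa$ different from it,
and define $\rho$ on the blocks set aside so that
$\rho u=\lambda+\rho(z+u)$. Then $\rho$ is a layout and $\rho z=\lambda$.

If $z$ is coloured, set no block aside. Instead, begin by choosing $z$ as
the element for the slot $(\col z,p)$ at some level in $Z_\kappa$, and then
proceed as above.
\end{proof}

\pg{The colouring.}
Apply Lemma~\ref{lem:generic} over $\F_2$, with $\cL$ the set of layouts
and $n$ a power of $2$. Extend $\pi$ to $U=X\oplus Y$ by putting $\pi Y=0$.
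Let $W=\F_2^2\times W_0$, where $W_0$ is an $\F_2$-space of size $n^2$. Let
$A_1,A_2,A_3$ be the three cosets of $W_0$ other than $W_0$ itself, and let
$A$ be their union. Write the $3n^2$ maps of the lemma as $\rho_w$ for
$w\in A$, with the first $n^2$ indexed by $A_1$. For distinct $w,w'\in A$,
\begin{equation}\label{eq:onto}
(\pi,\rho_w,\rho_{w'}):U\to K\times R\times R\quad\text{is onto.}
\end{equation}

Put $G=U\times W$, and colour two kinds of element.
\begin{itemize}
\item A \emph{sparse} element is $(h,0)$ with $h\in X$ coloured. It has the
colour of $h$, and we identify it with $h$.
\item A \emph{dense} element is $(x,w)$ with $w\in A_i$, $\pi x\in V^i$ and
$\rho_wx=0$, for some $i$. We call $\pi x$ its name, and give it the colour
of that name.
\end{itemize}

\begin{lemma}\label{lem:sound}
The colouring of $G$ satisfies (C1) and (C2).
\end{lemma}

\begin{proof}
Consider a family of coloured elements with sum $0$. It cannot contain
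exactly one dense element. If it contains exactly two, then they have the
same coordinate $w$, and we measure levels by $\rho_w$.

For (C1), take three coloured elements with sum $0$. If all are sparse,
they lie in one block, so their colours form a line. They are not all
dense, by Lemma~\ref{lem:names}(1). In the remaining case we have two dense
elements with names $p,p'$, and a sparse $h$ of level $0$ with
$\pi h=p+p'$. By (L1), $\pi h$ is a nonzero element of some $B_j$, of the
same colour as $h$. Hence $p,p'\in B_j$, and the colours again form a line.

Conversely, a sparse element has all the required decompositions within its
block. Let $z$ be dense with name $p\in B_j$. Each required pair of colours
occurs in a decomposition of $p$ in $B_j$, with one summand even and the
other a name $p'$. The even summand is $\pi h$ for a sparse $h\in X_j$ of
level $0$. Then $z+h$ is dense with name $p'$, as required.

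For (C2), take a critical quadruple in $G$. If its members are all sparse,
then, being distinct, they lie in one block, where (C2) holds. They are not
all dense, by Lemma~\ref{lem:names}(1). If exactly three are dense, their
$W$-coordinates sum to $0$, so one lies in each $A_i$. The sparse member
then has its $\pi$-value in $D$, which is impossible.

So suppose that we have two dense members with names $p\ne p'$, and two
sparse members $h\ne h'$. These have the same level $\lambda$, and
$\pi h+\pi h'=p+p'$. By (L3) there are three cases.

\pg{Case $\lambda\in Z_\kappa$.}
The elements $h,h'$ correspond to slots $(a_1,p_1)$ and $(a_2,p_2)$, and
$p_1+p_2=p+p'$. Since $p_1$ and $p_2$ lie in different components,
$\{p,p'\}=\{p_1,p_2\}$. The four colours are therefore the union of two
pairs from the type of $\kappa$. This type is free, so we have a
contradiction.

\pg{Case $\lambda=\lambda_j$.}
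Here $\pi h,\pi h',p,p'$ is a critical quadruple of names, contrary to
Lemma~\ref{lem:names}(1).

\pg{Case $\lambda=0$.}
Here $\pi h$ and $\pi h'$ are nonzero even elements of components. A sum of
two names cannot have nonzero even parts in two components. So $h$ and $h'$
lie in one block $X_j$, and $p,p'\in B_j$. By (C2) for $B_j$, the element
$h+h'$ is sparse, and $\pi h+p$ and $\pi h+p'$ are names in $B_j$. The sum
of $h$ with either dense member is therefore dense. The other three sums of
two members are equal to these three.
\end{proof}

\begin{lemma}[Prescribed types]\label{lem:spot}
Let $\kappa=(i,k,\Pi)$ be a pattern and let $w\in A_i$. If $\pi x=k$ and
$\rho_wx\in Z_\kappa$, then $(x,w)$ is blank and has the type of $\kappa$.
\end{lemma}

\begin{proof}
It is blank because $w\ne0$ and $\rho_wx\ne0$. It is not a sum of two
sparse elements. Nor is it a sum of two dense elements, since their
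$W$-coordinates would lie in the two cosets other than $A_i$, and this
would give $k\in E^i$. If it is the sum of a sparse $h$ and a dense
element, then $\rho_wh=\rho_wx$, so $h$ corresponds to a slot $(a,p)$.
Conversely, for each such $h$ the element $(x,w)+h$ is dense with name $p$.
\end{proof}

\begin{lemma}\label{lem:rich}
The colouring of $G$ satisfies (C4) and (C5).
\end{lemma}

\begin{proof}
Let $z=(x,w)\ne0$ and put $k_0=\pi x$. Throughout, patterns are supplied by
Lemma~\ref{lem:patterns} and types are read off by Lemma~\ref{lem:spot}. We
first prove (C4), for a colour $a$ and a free type $\Sigma$.

\pg{Case $w\in A_i$ and $\rho_wx\ne0$.}
Since $K$ is large, we can choose $k\notin E^i$ with $k+k_0\notin D$. Let
$\kappa=(i,k,\Pi)$ have type $\Sigma$. For any $p\in V^i$, the triple
$\kappa'=(i,k+k_0+p,\{(a,p)\})$ is also a pattern. By \eqref{eq:cover},
write $\rho_wx=\lambda+\lambda'$ with $\lambda\in Z_\kappa$ and
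$\lambda'\in Z_{\kappa'}$. The sparse element $h$ of level $\lambda'$ has
colour $a$ and $\pi h=k+k_0$. So $z+h$ is blank of type $\Sigma$.

\pg{Case $z$ is dense.}
Say $w\in A_i$, so that $k_0\in V^i$ and $\{a,\col k_0\}\in\Sigma$. Choose
$k$ with $k+k_0\notin D$, and a pattern $\kappa=(i,k,\Pi)$ of type $\Sigma$
with the slot $(a,k_0)$. Let $h$ correspond to this slot at some level in
$Z_\kappa$. Then $h$ has colour $a$, and $z+h$ is blank of type $\Sigma$.

\pg{Case $w\ne0$, and neither of the above.}
Write $w=w'+w''$ with $w'\in A_i$ and $w''\in A_l$. We claim that some
$p\in V^i$ of colour $a$ has $k_0+p\notin E^l$. This follows from
Lemma~\ref{lem:names}(2), provided that its exception does not apply. If
$w\notin A$, then $i=l$, so $V^i$ is not a summand of $E^l$. If $w\in A_m$,
then $E^l=V^i+V^m$; but $\rho_wx=0$ and $z$ is not dense, so
$k_0\notin V^m$. This proves the claim.

Let $\kappa=(l,k_0+p,\Pi)$ have type $\Sigma$. Since $w'\ne w''$,
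\eqref{eq:onto} gives $x'$ with $\pi x'=p$, $\rho_{w'}x'=0$ and
$\rho_{w''}(x+x')\in Z_\kappa$. Then $(x',w')$ has colour $a$, and
$z+(x',w')$ is blank of type $\Sigma$.

\pg{Case $w=0$.}
By Lemma~\ref{lem:names}(2), choose $p\in V^1$ of colour $a$ with
$k=k_0+p\notin E^1$. Let $\kappa=(1,k,\Pi)$ have type $\Sigma$. If $z$ is
sparse, we also require $(\col z,p)\in\Pi$; this is possible because
$k+p=k_0\notin D$ and $\{\col z,a\}\in\Sigma$.

There is $w'\in A_1$ with $\rho_{w'}x\in Z_\kappa$. If $x\notin X$ this
follows from Lemma~\ref{lem:generic}(b), and if $x\in X$ it follows from
that lemma together with Lemma~\ref{lem:layout}. Choose $x'$ with
$\pi x'=p$ and $\rho_{w'}x'=0$. Then $(x',w')$ has colour $a$, and
$z+(x',w')$ is blank of type $\Sigma$. This completes the proof of (C4).

\medskip
For (C5), write $w=w'+w''$ with $w'\in A_i$ and $w''\in A_l$. If $w=0$,
choose $w'=w''$ so that $\rho_{w'}x\ne0$, as we may by the argument of the
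last case. Since $K$ is large, we can write $k_0=k'+k''$ with
$k'\notin E^i$ and $k''\notin E^l$. Let $\kappa'=(i,k',\Pi')$ and
$\kappa''=(l,k'',\Pi'')$ have the two given types. There is $x'$ with
\[
\pi x'=k',\qquad\rho_{w'}x'\in Z_{\kappa'},\qquad
\rho_{w''}(x+x')\in Z_{\kappa''}.
\]
For $w\ne0$ this follows from \eqref{eq:onto}. For $w=0$ it follows from
\eqref{eq:cover}, since $(\pi,\rho_{w'})$ is onto. Then
$z=(x',w')+(x+x',w'')$ is the required decomposition.
\end{proof}

Lemmas~\ref{lem:sound} and~\ref{lem:rich} establish
Proposition~\ref{prop:complete}. It remains to assemble the reduction.

\pg{Proof of Theorem~\ref{thm:main}.}
Suppose that $\mathcal D$ is a decidable set as in the statement. Let
$\Gamma$ be the group of Theorem~\ref{thm:BW}, and let $v$ be a word in its
generators. Let $\mathcal W$ be the least set of words that contains $v$,
the relators and the generators, and is closed under subwords and formal
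inverses. This set is finite and contains the empty word.

Call a table $(S,T)$ a \emph{candidate} for $v$ if there is a surjection
$\theta:\mathcal W\to S$ such that:
\begin{itemize}
\item $\theta$ sends the empty word and every relator to $1$, and
$\theta v\ne1$;
\item $(\theta u,\theta(u^{-1}),1)\in T$ for all $u\in\mathcal W$;
\item $(\theta u,\theta u',\theta(uu'))\in T$ whenever $uu'\in\mathcal W$.
\end{itemize}
Up to isomorphism there are finitely many candidates, and they can be
listed. So we can decide whether $v$ has a candidate for which $M_T$ is a
$\CBI$-model belonging to $\mathcal D$. Say that $v$ is \emph{accepted} if
it does.

If $v$ is nontrivial in a finite quotient of $\Gamma$, then the image of
$\mathcal W$ in that quotient is a finitely induced candidate. By
Propositions~\ref{prop:seed} and~\ref{prop:complete}, its structure is a
$\CBI$-model realised in some $\Z_2^n$. So $v$ is accepted.

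Conversely, suppose that $v$ is accepted. Then some candidate has an
embedding $\sigma$, by Proposition~\ref{prop:force}. Send each generator
$\gamma$ to $\sigma_{\theta\gamma}$. By induction on length, each
$u\in\mathcal W$ evaluates to $\sigma_{\theta u}$. The relators therefore
evaluate to the identity and $v$ does not, so $v$ is nontrivial in
$\Gamma$. The set of accepted words thus contradicts
Theorem~\ref{thm:BW}. \qed

\section{Related and future work}
\label{sec:related}

We compare our results with earlier work in three areas.

\pg{Undecidable representation problems:}
The undecidability proof of Hirsch and Hodkinson~\cite{HH01} uses tilings
of the plane, and its algebras are not integral. Hirsch and
Jackson~\cite{HJ12} proved both representability and finite
representability undecidable for signatures without converse, including
Boolean monoids and lattice-ordered monoids. We take from them the idea of
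reducing from the embedding problem for partial group tables, a problem
that goes back to Evans~\cite{Evans53}. Splitting a table into three sorts
is also a known device~\cite{HKMST97}. Forcing a configuration inside the
neighbourhood of a single point, with further atoms covering the remaining
pairs, follows the general plan of~\cite{HH01}. Our main contribution is
Proposition~\ref{prop:complete}, which completes such a configuration
inside a finite group, using a set of atoms that depends on the scheme but
not on the size of the seed.

\pg{Flexible atoms:}
Jipsen, Maddux and Tuza~\cite{JMT95} gave finite representations for the
symmetric algebras in which every triangle of non-identity atoms is
allowed. Alm, Maddux and Manske~\cite{AMM08} treated the opposite extreme,
in which every allowed triangle contains the flexible atom. Both papers use
probabilistic constructions. Related questions about finite graphs with
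extension properties are discussed by Cherlin~\cite{Cherlin11}. The
combination of a dense bipartite graph with a sparse graph inside a part,
which we use in Section~\ref{sec:flex}, has a precedent in constructions of
triangle-free graphs with such properties~\cite{EL15}. Our representations
are very large, and it would be useful to have good bounds on the least
possible size. We also do not know whether cyclic groups suffice in the
commutative case.

\pg{Bunched logics:}
Validity in $\CBI$ is undecidable~\cite{BK14}, as is validity in Boolean
BI~\cite{KNSS95,BK14,LG13} and in BI~\cite{GJKR26}.
Corollary~\ref{cor:undec} concerns a different problem, in which a finite
countermodel is already at hand. It strengthens the distinction between
relational and partial functional models in~\cite[Prop.~2.10]{BC10} by
showing that the finite models responsible for this distinction cannot be
recognised. It also limits what a relational analogue of the group
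completion can achieve: no effective construction of a finite group from a
finite model can succeed in realising every model that has a finite
realisation.

All the $\CBI$-models that we construct satisfy $\infty=e$. Many of the
resource models in~\cite{BC10} are instead effect algebras, in which
$\infty$ cannot be extended. We leave open whether
Theorem~\ref{thm:flex} has an analogue for those models.

\end{document}
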